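# L-equivalence of genus one curves beyond degree five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shinder and Zhang proved that a genus one curve $X$ with a line bundle of degree 5 is L-equivalent to $\mathrm{Jac}^2X$, and asked what happens in higher degree. We prove that their theorem holds up to torsion in every prime degree. We also prove that it fails integrally in degree 13 and in every degree at least 16. The obstruction is a new additive invariant with values in the Picard group of the modular curve $X_1(d)$. It follows that the Grothendieck ring of varieties over $\mathbb C(u)$ has torsion, and that its localization at $\mathbb L$ does not inject into the dimensional completion.

## 1. Introduction

All ground fields have characteristic zero. Two varieties are *L-equivalent* if their classes agree in $K_0(\mathrm{Var}_K)[\mathbb L^{-1}]$.

Let $X$ be a genus one curve with a line bundle of degree $d$, and let $\gcd(a,d)=1$. Then $\mathrm{Jac}^aX$ is derived equivalent to $X$ [AKW], and it is isomorphic to $X$ if $a\equiv\pm1 \pmod d$. Shinder and Zhang [SZ, Question 1.2] asked when the two curves are L-equivalent.

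**Previous results.** For $d=5$, Shinder and Zhang proved $\mathbb L^4([X]-[\mathrm{Jac}^2X])=0$, and the same for elliptic surfaces of index five. Lin and Shinder [LS] realized this pair by a link between a quadric threefold and $\mathbb P^3$, which lowers the exponent to 1. I know of no result in either direction for $d>5$, apart from cases where the curves are isomorphic or have index five. Derived equivalent varieties that are not L-equivalent are known among abelian varieties [Ef, IMOU] and hyperkähler varieties [Me]. Those examples are distinguished by Hodge structures, whereas our curves are geometrically isomorphic.

**New results.** The first theorem contains the theorem of [SZ] as the case $p=5$.

**Theorem A.** *For every prime $p\ge5$ there is an integer $N_p\ge1$, with $N_5=1$, such that every genus one curve $X/K$ with a line bundle of degree $p$ satisfies*
$$N_p\,\mathbb L^{p-1}\big([X]-[\mathrm{Jac}^2X]\big)=0 .$$
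*Moreover $[X]=[\mathrm{Jac}^2X]$ in the dimensional completion of $K_0(\mathrm{Var}_K)[\mathbb L^{-1}]$.*

*Over an algebraically closed field, both statements also hold for relatively minimal elliptic surfaces of multisection index $p$ without multiple fibres, in particular for elliptic K3 surfaces of index $p$.*

The second theorem shows that $N_p$ cannot be removed for $p\geq 13$. The curve $X_1(d)$ has genus at least two exactly when $d=13$ or $d\ge16$. Write $\langle a\rangle$ for its diamond automorphisms.

**Theorem B.** *Let $K$ be a discretely valued field of residue characteristic zero, and let $\kappa((u))$ be the completion of its maximal unramified extension. Let $X/K$ be a genus one curve whose Jacobian has good reduction, with residual $j$-invariant transcendental over $\mathbb Q$. Suppose that the torsor $X$ has order $d$ over $\kappa((u))$, where $d=13$ or $d\ge16$.*

*If $\gcd(a,d)=1$ and $N\mathbb L^n([X]-[\mathrm{Jac}^aX])=0$, then the divisor $N(\langle a\rangle\infty-\infty)$ on $X_1(d)$ is principal. In particular, $X$ and $\mathrm{Jac}^aX$ are not L-equivalent unless $a\equiv\pm1\pmod d$.*

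**Corollary C.** *Let $K=\mathbb C(u)$ or $\mathbb C((u))$.*

1. *For $d=13$ and each $d\ge16$, there is a genus one curve $X/K$ with a line bundle of degree $d$ such that the derived equivalent curves $\mathrm{Jac}^aX$, $a\in(\mathbb Z/d)^\times/\pm1$, are pairwise not L-equivalent.*
2. *The groups $K_0(\mathrm{Var}_K)$ and $K_0(\mathrm{Var}_K)[\mathbb L^{-1}]$ have nonzero torsion. The latter does not inject into its dimensional completion.*

*Proof.* Take $E/\mathbb C$ with transcendental $j$-invariant and an embedding $\mu_d\subset E$. The curve $X=(E\times\mathrm{Spec}\,K(u^{1/d}))/\mu_d$ has a divisor of degree $d$, and has order $d$ over $\mathbb C((u))$. For (1), apply Theorem B to each $\mathrm{Jac}^aX$. For (2), take $d=13$ and $a=2$, and use Theorem A as well. ∎

I know of no earlier example of either phenomenon in (2). The integral question remains open for $7\le d\le12$ and $d=14,15$. No non-vanishing is claimed for surfaces over $\mathbb C$.

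**Sources of the methods.** Section 2 extends the incidence argument of [Bo, Ma, SZ], using the Pfaffian geometry of elliptic normal curves (compare [Fi]). The idea of extracting additive invariants from the summands of quantum cohomology is due to Katzarkov, Kontsevich, Pantev and Yu [KKPY]. The use of a torus action and shift operators to study blow-ups follows Iritani [I2]. Two steps here are new. Genus one invariants attach points of $X_1(d)$ to certain summands, and a reciprocity law for the Seidel element shows that the sum of these points is additive.

## 2. Proof of Theorem A

Write $p=2r+1$, $q=\mathbb L$ and $[n]_q=1+\dots+q^{n-1}$. For $a\in G=(\mathbb Z/p)^\times/\pm1$ put $x_a=[\mathrm{Jac}^aX]$.

Each $\mathrm{Jac}^aX$ has a line bundle of degree $p$, and $\mathrm{Jac}^b\mathrm{Jac}^aX\cong\mathrm{Jac}^{ab}X$. For $a,c\in G$ there is a morphism $\mathrm{Jac}^cX\to\mathrm{Jac}^aX$, so their product is $\mathrm{Jac}^cX\times\mathrm{Jac}^0X$. A Poincaré bundle exists in every degree prime to $p$. Hence
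$$x_ax_c=x_1^2,\qquad [\mathrm{Sym}^iX]=[i]_q\,x_i\quad(0<i<p).\tag{2.1}$$

**Proposition 2.1.** *We have $q^{p-1}\sum_{i=1}^r c_i(q)\,x_i=0$, where*
$$c_i=[p-2i]_q\binom i2_q-[i]_q^2\,[r-i]_{q^2}=\frac{q^{2i}+q^{p-2i}-q^i-q^{p-i}}{q(1-q)(1-q^2)} .$$

*Proof.* Let $L$ have degree $p$. A point $\xi$ of $\mathbb P=\mathbb P\,\mathrm{Ext}^1(L,\mathcal O)=\mathbb P\,H^0(L)^*$ gives a rank two bundle $E_\xi$. Geometrically, $E_\xi$ is either the unique stable bundle with determinant $L$, or a sum of line bundles of degrees $i$ and $p-i$ with $1\le i\le r$. Let $Z_i\subset\mathbb P$ be the locus of the second kind. On $Z_i$ the destabilizing subbundle is $L(-D_\xi)$, for an effective divisor $D_\xi$ of degree $i$.

For $D$ effective of degree $i\le r$, the point $\xi$ lies in the span of $D$ exactly when $L(-D)\to L$ lifts to $E_\xi$. This means that $E_\xi$ is unstable and $D\ge D_\xi$. Counting pairs $(D,\xi)$ gives
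$$[i]_q^2\,x_i=\sum_{j=1}^i[Z_j][\mathrm{Sym}^{i-j}X].\tag{2.2}$$

Since $\dim Z_i\le2i-1<p-1$, some $K$-point of $\mathbb P$ gives a geometrically stable bundle $V$. Let $Z_i'$ be the variety of its line subbundles of degree $i$. For $1\le i\le r$, the rank one subsheaves of degree $i$ form a $\mathbb P^{p-2i-1}$-bundle over $\mathrm{Jac}^iX$. Saturating them gives
$$[p-2i]_q\,x_i=\sum_{j=i}^r[Z_j'][\mathrm{Sym}^{j-i}X].\tag{2.3}$$

The space $W=H^0(V)$ has dimension $p$ and carries the skew forms $\omega_\xi(s,s')=\xi(s\wedge s')$. The form $\omega_\xi$ is the connecting map $\mathrm{Hom}(V,L)\to\mathrm{Ext}^1(V,\mathcal O)$, so its kernel is $\mathrm{Hom}(V,E_\xi)$. This has dimension $p-2i$ on $Z_i$, and dimension 1 when $E_\xi$ is stable.

Let $\mathcal I\subset\mathrm{Gr}(2,W)\times\mathbb P$ be the variety of pairs $(U,\xi)$ with $\omega_\xi|_U=0$. A plane is isotropic for every $\xi$ exactly when its sections lie in a line subbundle of $V$. Therefore
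$$[\mathcal I]=[\mathrm{Gr}(2,p)]\,[p-1]_q+q^{p-1}\sum_{i=1}^r\binom i2_q[Z_i'].$$

For a skew form with kernel of dimension $k$, the variety of isotropic planes has a class $h_k\in\mathbb Z[q]$, as one sees by stratifying by the intersection with the kernel. In families of constant rank these varieties are Zariski locally trivial. Over $\mathbb F_q$ there are $q^{2p-1}+(q-1)q^{p-1+k}$ orthogonal pairs of vectors. Taking differences and dividing by $|\mathrm{GL}_2(\mathbb F_q)|$ gives $h_{p-2i}-h_1=q^{p-1}[r-i]_{q^2}$. Thus also
$$[\mathcal I]=[p]_q\,h_1+q^{p-1}\sum_{i=1}^r[r-i]_{q^2}[Z_i].$$

Solve the triangular systems (2.2) and (2.3) using (2.1), and compare the two expressions. We obtain
$$q^{p-1}\sum_i c_ix_i+P_0(q)+x_1^2P_2(q,x_1)=0,$$
where the integer polynomials $P_0,P_2$ depend only on $p$. For a complex elliptic curve all $x_i$ are equal, and the Hodge–Deligne polynomial shows that $q$ and $x_1$ are algebraically independent. So $P_0=P_2=0$. ∎

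Let $\sigma_a$, $a\in G$, be the basis of $\mathbb Z[G]$, and put $\Lambda=\mathbb Z[G]/(\sum_a\sigma_a)$. In $\Lambda[q]$ the polynomial $\Theta=\sum_{j=1}^{p-1}\sigma_jq^j$ satisfies $\Theta(0)=\Theta(1)=\Theta'(1)=\Theta(-1)=0$. Hence
$$g=\frac{\Theta}{q(1-q)(1-q^2)}\in\Lambda[q]$$
is monic of degree $p-5$, with $g(0)=1$.

The ideal $\mathfrak a=(\sigma_2-1)\mathbb Z[G]$ is a $\Lambda$-module. Define $\nu:\mathfrak a[q]\to K_0(\mathrm{Var}_K)$ by $\sigma_aq^i\mapsto x_a\mathbb L^i$. We have $\sum c_i\sigma_i=(\sigma_2^{-1}-1)g$. So Proposition 2.1, applied to every $\mathrm{Jac}^aX$, says that $\nu$ kills $q^{p-1}g\,\mathfrak a[q]$.

Symmetric powers give more relations. The zeta function $Z(y,T)=\sum[\mathrm{Sym}^my]T^m$ turns sums into products, and $Z(\mathbb Ly,T)=Z(y,\mathbb LT)$ [Gö, Lemma 4.4]. By (2.1),
$$Z(x_a-x_b,T)\equiv1+\sum_{0<m<p}[m]_q(x_{ma}-x_{mb})T^m\pmod{T^p},$$
and any product of two differences $x_a-x_b$ vanishes. So for $0<m<p$ the coefficient of $T^m$ in $Z(\nu(f),T)$ is $\nu([m]_q\sigma_mf(q^m))$. It follows that
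$$\nu\ \text{ kills }\ q^{m(p-1)}[m]_q\,g(q^m)\,\mathfrak a[q]\qquad(0<m<p).\tag{2.4}$$

**Lemma 2.2.** *The polynomials $[m]_q\,g(q^m)$, $0<m<p$, generate an ideal of $\Lambda[q]$ containing a positive integer $N_p$.*

*Proof.* Let $\chi$ be a nontrivial character of $G$. It suffices to show that the polynomials $[m]_q\,g_\chi(q^m)$ have no common complex zero.

For a periodic sequence $b$ of mean zero, the rational function $\sum_{j\geq1} b_jq^j$ has value $L(0,b)$ and derivative $L(-1,b)$ at $q=1$. Put $F=\sum\chi(j)q^j=\Theta_\chi/(1-q^p)$. Since $L(-1,\chi)\ne0$, the zero of $F$ at $1$ is simple. Since $F(-q)=2\chi(2)F(q^2)-F(q)$, so is the zero at $-1$. Thus $g_\chi$ does not vanish at $0,1,-1$.

Suppose $\zeta$ is a common zero. As $\deg g_\chi<p-1$, it must be a root of unity of some order $n$ with $3\le n<p$. Then $F$ vanishes at all nontrivial $n$-th roots of unity. Choose $f\mid n$ equal to 4 or to an odd prime, and an odd primitive character $\psi$ modulo $f$. By Fourier inversion, $\sum\chi\psi(j)q^j$ vanishes at $q=1$. This contradicts $L(0,\chi\psi)\ne0$, which holds because $\chi\psi$ is odd and primitive. ∎

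By (2.4) and the lemma, $N_pq^n$ kills the image of $\nu$ for large $n$. So does $q^{p-1}g$, and $g\equiv1\pmod q$. Hence $N_pq^{p-1}(x_1-x_2)=0$. For $p=5$ we have $g=1$, so we may take $N_5=1$.

Because $g$ is monic, the group $\nu(q^{p-1}\mathfrak a[q])$ is finitely generated, hence finite. So $(\mathbb L^m-\mathbb L^n)(x_1-x_2)=0$ for some $m>n$. After inverting $\mathbb L$ we have $x_1-x_2=\mathbb L^{-j(m-n)}(x_1-x_2)$ for every $j$. This element therefore vanishes in the completion.

For an elliptic surface, both relations spread out from the generic fibre over an open subset of the base, as in [SZ]. The remaining fibres of the two surfaces are isomorphic, since both surfaces are étale locally isomorphic to the Jacobian fibration. This proves Theorem A. ∎

## 3. Gromov–Witten series in a family

From now on $d=13$ or $d\geq16$. Put $\mu=\mu_d$, $B=Y_1(d)$ and $\bar B=X_1(d)$. Fix a smooth connected affine complex curve $S$ with a nonconstant map $S\to B$. Cohomology has complex coefficients, and
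$$\mathsf V=H^2(S\times B)=H^1(S)\otimes H^1(B).$$

A *family* is a smooth projective morphism $Y\to S$ with a fibrewise $\mu$-action and a linearized relatively ample line bundle $h$. Put $\mathcal H=\mathcal H_Y=H^{\rm even}([Y/\mu])$. Curve classes $\beta$ lie in $\Gamma_Y=H_2([Y/\mu],\mathbb Z)/\text{torsion}$.

Let $\mathcal M_{0,n,\beta}$ be the stack of stable maps from ordinary nodal curves of genus zero to the fibres of $[Y/\mu]\to S$. Define $\mathcal M_{1,n,\beta}$ likewise, with two further conditions:

* the curve has a smooth genus one component, its *core*;
* the induced $\mu$-torsor on the curve is connected.

The torsor is then a point of order $d$ on the Jacobian of the curve. This defines $\varpi:\mathcal M_{1,n,\beta}\to S\times B$.

These stacks are open in the stacks of twisted stable maps, which are proper over $S$ [AV]. When the markings are untwisted, no separating node is twisted, because the monodromy around it is trivial. Hence $\varpi$ and the genus zero evaluation maps are proper.

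We use the virtual classes relative to $S$, with their usual base change, forgetful, splitting and degree zero properties [Be, AGV]. Since $\mathcal H$ has no Poincaré pairing, in genus zero we push forward along a distinguished marking $0$, the *root*. We verify the part of Givental's formalism that we need in this form.

For $\mathbf t\in\mathcal H[[z]]$, write $\mathbf t(\psi_i)$ for the corresponding insertion at marking $i$. Omitting unstable terms, set
$$\mathcal J(\mathbf t)=-z+\mathbf t+\sum_{n,\beta}\frac{Q^\beta}{n!}\,\mathrm{ev}_{0*}\Big(\frac{\prod_{i=1}^n\mathbf t(\psi_i)}{-z-\psi_0}\cap[\mathcal M_{0,1+n,\beta}]^{\rm vir}\Big),$$
$$\mathcal F(\mathbf t)=\text{the $\mathsf V$-component of }\sum_{n,\beta}\frac{Q^\beta}{n!}\,\varpi_*\Big(\prod_{i=1}^n\mathbf t(\psi_i)\cap[\mathcal M_{1,n,\beta}]^{\rm vir}\Big).$$
The terms of $\mathcal F$ with $\beta=0$ vanish. Indeed, that moduli stack is the product of $Y^\mu$ with a stack of curves with torsors, and all classes involved are sums of exterior products of even classes.

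Let $\langle a_1,\dots,a_m\rangle$ be minus the $z^{-1}$-coefficient of $\partial_{a_1}\cdots\partial_{a_m}\mathcal J$. For $\tau,a,b\in\mathcal H$ put
$$a\star_\tau b=\langle a,b\rangle|_{\mathbf t=\tau},\qquad M_\tau a=\partial_a\mathcal J(\tau),\qquad\Phi(\tau)=\mathcal F(\tau),\qquad\theta=d\Phi .$$
The quantum product $\star$ is commutative and associative, with unit 1. We extend $M_\tau$ linearly in $z$.

Given an equivariant bundle $N$ and an invertible multiplicative class $\mathbf c$, the *twisted theory* caps each virtual class with $\mathbf c(R\pi_*f^*N)$ and replaces $\mathrm{ev}_{0*}$ by $\mathbf c(N)^{-1}\mathrm{ev}_{0*}$. Here $\pi$ is the universal curve and $f$ is the universal map. Everything in this section holds for products of such twists.

Let $D(\cdot|\cdot)$ denote the boundary divisor separating the indicated data. The standard relations on stacks of prestable curves are as follows:

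* $\psi_i=D(i|j,k)$ and $\psi_i+\psi_j=D(i|j)$ in genus zero (see [LP] for the second);
* $\psi_i=D(i|\text{core})$ in genus one, since the Hodge class comes from $H^2(B)=0$.

With the splitting property they give, for $a,b\in\mathcal H[z]$,
$$\partial_{za}\mathcal F=\partial_{\langle a\rangle}\mathcal F,\qquad\partial_{za}\partial_b\mathcal J=\partial_{\langle a\rangle}\partial_b\mathcal J,\tag{3.1}$$
$$\partial_{za}\mathcal J=z\,\partial_a\mathcal J+\partial_{\langle a\rangle}\mathcal J,\tag{3.2}$$
and, for $a,b\in\mathcal H$,
$$z\,\partial_aM_\tau b=-M_\tau(a\star_\tau b).\tag{3.3}$$

Following Dijkgraaf and Witten [DW], put $\mathsf v(\mathbf t)=\langle1\rangle$. The string equation gives $\mathsf v(\tau)=\tau$ for $\tau\in\mathcal H$.

**Lemma 3.1.** *We have $\mathcal F(\mathbf t)=\Phi(\mathsf v(\mathbf t))$. Every first derivative of $\mathcal J$ at $\mathbf t$ lies in $M_{\mathsf v(\mathbf t)}\mathcal H[[z]]$.*

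*Proof.* By (3.1), the vector fields $\partial_{za}-\partial_{\langle a\rangle}$ kill $\mathcal F$, $\partial_b\mathcal J$ and $\mathsf v$.

A series killed by these fields and vanishing on $\mathcal H$ is zero. Indeed, $\langle a\rangle$ vanishes at $Q=\mathbf t=0$, so the lowest order part of the series is killed by all $\partial_{za}$, and hence vanishes.

Therefore $\mathcal F$ and $\partial_b\mathcal J$ take the same values at $\mathbf t$ and at $\mathsf v(\mathbf t)$. The last assertion follows from (3.2) by induction on the power of $z$. ∎

**Lemma 3.2.** *Consider a second theory $\mathcal J'$ satisfying (3.3). Suppose that $C\mathcal J'(\tau)=\mathcal J(\mathbf t(\tau))$, where $C$ is a $z$-linear operator independent of $\tau$. Put $v=\mathsf v(\mathbf t(\tau))$ and $\Psi=M_v^{-1}CM'_\tau$. Then $\Psi$ has no negative powers of $z$, and $\Psi_0=\Psi|_{z=0}$ satisfies*
$$\Psi_0(a\star'b)=dv(a)\star\Psi_0(b).$$
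*If $\Psi_0$ is surjective, then $dv$ is a homomorphism of unital algebras.*

*Proof.* The first assertion is Lemma 3.1. Apply $z\partial_a$ to $CM'b=M_v\Psi b$ and use (3.3). This gives $\Psi(a\star'b)=dv(a)\star\Psi b-z\,\partial_a\Psi b$. Now set $z=0$. The last assertion follows from associativity. ∎

## 4. The invariant

Let $T_n$ be the Hecke correspondence $(E,\rho)\mapsto\sum_C(E/C,\rho)$ on $B$. The sum is over subgroups $C$ of order $n$ meeting $\mathbb Z\rho$ trivially. Pulling back to $S\times B$ gives classes $[T_n]\in\mathsf V$.

The space $H^1(\bar B)\otimes H^1(\bar B)$ injects into $\mathsf V$, so these classes span a copy of the complex Hecke algebra of $S_2(\Gamma_1(d))$. This algebra is dual to $S_2(\Gamma_1(d))=H^0(\bar B,\Omega^1)$ under $(T,f)\mapsto a_1(Tf)$ [DI, §12.4]. Hence there is a $\mathsf V$-valued regular one-form $\Omega$ on $\bar B$, whose components span $H^0(\bar B,\Omega^1)$, such that
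$$\langle b\rangle^*\Omega=\sum_{n\ge1}[T_n\langle b\rangle]\,q^n\,\frac{dq}q\qquad(b\in(\mathbb Z/d)^\times).\tag{4.1}$$
Here and below, $q$ is the usual parameter at the cusp $\infty$.

For a family $Y$, consider the algebraic group
$$U_Y=\mathrm{Hom}(\Gamma_Y,\mathbb C^*)\times\mathcal H^0\times\mathcal H^{\ge4}.$$
It is a rational variety with Lie algebra $\mathcal H$. Put $R_Y=\mathcal O(U_Y)[[t]]$, a regular noetherian domain on which $\mathcal H$ acts by derivations $\partial_a$.

By the string and divisor equations and a dimension count, the coefficient of $Q^\beta$ in $\star$ or $\theta$ is $e^{\tau\cdot\beta}$ times a polynomial on $\mathcal H^{\ge4}$. Substitute $Q^\beta e^{\tau\cdot\beta}=t^{h\cdot\beta}x^\beta$, where $x^\beta$ is the character given by $\beta$. Then $\star$ and $\theta$ are defined over $R_Y$.

Let $\mathbf K$ be an algebraic closure of $\mathrm{Frac}\,R_Y$. The derivations extend uniquely to $\mathbf K$.

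**Definition.** A primitive idempotent $e$ of $(\mathcal H\otimes\mathbf K,\star)$ is *modular* if $\theta(e\star-)\ne0$ and there is a point $P_e\in\bar B(\mathbf K)$ such that
$$\theta(e\star a)=(P_e^*\Omega)(\partial_a)\qquad\text{for all }a\in\mathcal H.$$

The image of $\theta(e\star-)$ is then a line in $\mathsf V\otimes\mathbf K$, and this line is the image of $P_e$ under the canonical map of $\bar B$. Since $\bar B$ has genus at least two, it determines $P_e$ up to a possible hyperelliptic involution. That involution changes the sign of $\Omega$, so $P_e$ is unique.

The same argument shows that $P_e$ is algebraic over the field of definition of $\theta(e\star-)$. So modularity is unaffected by enlarging $\mathbf K$ compatibly with the derivations.

The divisor $\sum_{e\text{ modular}}P_e$ is Galois invariant. It gives a point $\delta_Y$ of the Picard scheme of $\bar B$ over $\mathrm{Frac}\,R_Y$. A rational map from a regular noetherian scheme to a proper variety with no rational curves extends everywhere [GLL, Proposition 6.2]. So $\delta_Y$ extends over $\mathrm{Spec}\,R_Y$. Its restriction to $U_Y=\{t=0\}$ is constant, because $U_Y$ is rational. Define
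$$I(Y,h)=\delta_Y|_{t=0}\in\mathrm{Pic}(\bar B).$$
This invariant is additive on disjoint unions.

**Lemma 4.1.** *Let $\mathcal E\to S$ be an elliptic curve with an embedding $\iota:\mu\to\mathcal E$, and let $\mathcal E'=\mathcal E/\mu$. Suppose that $S\to B$ classifies $(\mathrm{Pic}^0\mathcal E',\rho)$, where $\rho$ is the class of the torsor $\mathcal E\to\mathcal E'$. For $a$ prime to $d$, let $\mathcal E_a$ be $\mathcal E$ with $\mu$ acting by translation through $a\iota$. Then $I(\mathcal E_a,h)=[\langle a\rangle^{-1}\infty]$.*

*Proof.* The quotient is $\mathcal E'$, and the torsor has class $a^{-1}\rho$. The fibres contain no rational curves, so $\star$ is the cup product and the only primitive idempotent is 1.

Let $\beta_0$ be the fibre class. The stack $\mathcal M_{1,0,n\beta_0}$ parametrizes the degree $n$ étale covers of fibres on which the torsor stays connected. These are rigid and unobstructed relative to $S$, and each has $n$ automorphisms. Dually, they are the subgroups $C$ in the definition of $T_n$. By the divisor equation,
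$$\Phi=\sum_{n\ge1}\frac{q^n}n\,[T_n\langle a^{-1}\rangle],\qquad q=t^{h\cdot\beta_0}x^{\beta_0}.$$
By (4.1), the idempotent 1 is modular. Its point is the image under $\langle a\rangle^{-1}$ of the point with parameter $q$. At $t=0$ this is $\langle a\rangle^{-1}\infty$. ∎

## 5. A reciprocity law for torus actions

Let $W$ be a family with a fibrewise action of $\mathbb T=\mathbb C^*$ commuting with $\mu$. Let $F$ run over the $\mu$-orbits of connected components of $W^{\mathbb T}$. Decompose the normal bundle of $F$ by weights as $N=\bigoplus_wN_w$, and put $c_F=\sum_w w\,\mathrm{rk}\,N_w$.

**Theorem 5.1.** $\ \sum_Fc_F\,I(F,h|_F)=0$.

We may assume that $[W/\mu]$ is connected. Let $\lambda$ be the equivariant parameter and $\epsilon=\lambda^{-1}$. We use the $\mathbb T$-equivariant theory of $W$, with $Q^\beta=t^{h\cdot\beta}$. Its state space $\mathcal H_W$ is free over $\mathbb C[\lambda]$, by the Białynicki-Birula decomposition. Let $\tau=(\tau_i)$ be coordinates for a basis. By properness, $\star$ and $\theta$ are defined over the first of the rings
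$$R=\mathbb C[\lambda][[t,\tau]]\ \subset\ R'=\mathbb C((\epsilon))[[t,\tau]].$$
Define modular idempotents of $W$ as in Section 4, using the derivations $\partial/\partial\tau_i$.

### Step 1. Localization

This is the argument of Givental, Brown [Br] and Fan–Lee [FL], using virtual localization [GP, CKL]. The coefficients of $\mathcal J_W(\tau)$ are rational in $z$, and we expand them at $z=0$.

Call a fixed genus zero map a *tail* if its root lies on a component that is not mapped into $W^{\mathbb T}$. On tails, $\psi_0$ has nonzero weight and is invertible. Let $\mathbf t_F$ be $\tau|_F$ plus the contribution of tails to $i_F^*\mathcal J_W(\tau)$. It is a power series in $z$ and vanishes at $t=\tau=0$.

Any other fixed map with root on $F$ consists of a maximal connected subcurve that contains the root and maps into $F$, with tails attached. The same holds in genus one with the core in place of the root, since a torus acts trivially on a smooth genus one curve.

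In the localization formula, the subcurve contributes its virtual class divided by the Euler class $e_{\mathbb T}(R\pi_*f^*N)$. Each attaching node contributes $e_{\mathbb T}(N)/(-\psi-\psi_0)$, where $\psi$ belongs to the subcurve and $\psi_0$ to the tail. Summing over a marking or a tail at each special point of the subcurve gives the insertion $\mathbf t_F(\psi)$. So, for the theory of $F$ twisted by the inverse Euler class of $N$,
$$i_F^*\mathcal J_W(\tau)=\mathcal J_F^{\rm tw}(\mathbf t_F),\qquad\Phi_W(\tau)=\sum_F\mathcal F_F^{\rm tw}(\mathbf t_F).$$

Put $\sigma_F=\mathsf v(\mathbf t_F)$ and $\Psi_F=(M_{\sigma_F}^{\rm tw})^{-1}i_F^*M_W$. At $t=\tau=0$, both $d\sigma_F$ and $\Psi_F$ equal $i_F^*$. Lemmas 3.1 and 3.2, with the localization isomorphism in cohomology, give an isomorphism of algebras and an identity of potentials:
$$(d\sigma_F)_F:\ \mathcal H_W\otimes R'\xrightarrow{\ \sim\ }\prod_F(\mathcal H_F\otimes R',\star^{\rm tw}_{\sigma_F}),\qquad\Phi_W=\sum_F\Phi_F^{\rm tw}(\sigma_F).\tag{5.1}$$

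### Step 2. Removing the twist

This is the quantum Riemann–Roch argument of Coates and Givental [CG]. In weight $w$ the inverse Euler class is
$$(w\lambda)^{-\mathrm{rank}}\exp\sum_{k\ge1}(-1)^k(k-1)!\,(\epsilon/w)^k\,\mathrm{ch}_k .$$
By Riemann–Roch, in both genera the rank factors (including the one at the root) amount to the rescaling
$$Q^\beta\mapsto Q^\beta\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta}.\tag{5.2}$$

Set this rescaling aside. Work over $\mathbb C[[\epsilon]]$ with unspecialized variables $Q^\beta$, and multiply the exponent above by a parameter $s$. This gives series $\mathcal J^s$ and $\mathcal F^s$. With Bernoulli numbers $B_m$, where $B_1=-\frac12$, put
$$A_{N,k}(z)=\sum_{l+m=k+1}\frac{B_m}{m!}\,\mathrm{ch}_l(N)\,z^{m-1},\qquad A=\sum_{w,\,k\geq1}(-1)^k(k-1)!\,(\epsilon/w)^kA_{N_w,k}.$$
Write $[\ ]_+$ and $[\ ]_-$ for the parts of nonnegative and negative degree. We claim that
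$$\big(\partial_s+\partial_{[A\mathcal J^s]_+}\big)\mathcal F^s=0,\qquad\big(\partial_s+\partial_{[A\mathcal J^s]_+}\big)\mathcal J^s=A\mathcal J^s.\tag{5.3}$$

By linearity it suffices to treat the insertion of a single class $\mathrm{ch}_k(R\pi_*f^*N)$, with $A=A_{N,k}$. Grothendieck–Riemann–Roch for the universal curve, in the form used in [CG], reads
$$\mathrm{ch}_k(R\pi_*f^*N)=\pi_*\big(\psi A(\psi)\big)-\sum_iA_+(\psi_i)+\frac12\,j_*\frac{A_+(\psi')-A_+(-\psi'')}{\psi'+\psi''}.$$
Here $\psi$ belongs to the extra marking, and $j$ is the map from the stack of nodes with ordered branches. The terms contribute as follows.

* The first term gives the derivative in the direction $zA$. Its corrections, which come from comparing $\psi_i$ with $\pi^*\psi_i$, combine with the second term. Together they replace an insertion $a(\psi_i)$ by $-[Aa]_+(\psi_i)$. At ordinary markings this is the derivative in the direction $-[A\mathbf t]_+$.
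* Every node separates, and exactly one side contains the root or the core. This cancels the factor $\frac12$. By splitting, the third term gives the derivative in the direction $-[A\mathcal J_-]_+$.

These three directions add up to $-[A\mathcal J]_+$. Since the degree zero terms of $\mathcal F$ vanish, this proves the first equation.

In genus zero there are two more contributions. The first comes from the root, including the derivative of $\mathbf c(N)^{-1}$. Since $A(z)+A(-z)=-\mathrm{ch}_kN$, we have
$$-\Big[\frac{A(\psi)}{-z-\psi}\Big]_{+\text{ in }\psi}-\frac{\mathrm{ch}_kN}{-z-\psi}=\Big[\frac{A(z)}{-z-\psi}\Big]_{-\text{ in }z},$$
so the root contributes $[A\mathcal J_-]_-$. Second, $\mathcal M_{0,3,0}$ is not a universal curve. Removing its term from $\partial_{zA}\mathcal J$ contributes $\mathrm{ch}_{k+1}(N)\,\mathbf t(0)/z=[A\mathbf t]_-$. This proves (5.3).

Now solve $d\mathbf t/ds=[A\mathcal J^s(\mathbf t)]_+$ order by order in $\epsilon$, with $\mathbf t|_{s=1}=\sigma\in\mathcal H_F$. Put $\mathbf t^0=\mathbf t|_{s=0}$. By (5.3),
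$$e^{-A}\mathcal J^1(\sigma)=\mathcal J^0(\mathbf t^0),\qquad\mathcal F^1(\sigma)=\mathcal F^0(\mathbf t^0).$$
By Lemmas 3.1 and 3.2, the map $v(\sigma)=\mathsf v(\mathbf t^0)=\sigma+O(\epsilon)$ identifies the twisted product and potential with the untwisted ones.

### Step 3. Comparing modular idempotents

Restore (5.2), put $Q^\beta=t^{h\cdot\beta}$, and let $v_F=v(\sigma_F)$. Define $\phi_F:R_F\to R'$ by
$$t\mapsto t,\qquad x^\beta\mapsto e^{v_F\cdot\beta}\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta},$$
sending the remaining coordinates to those of $v_F$. The exponential makes sense because $v_F=O(\epsilon)$ at $t=\tau=0$. Modulo $t$ this is a formal submersion to the irreducible variety $U_F$. So $\phi_F$ is injective modulo $t$, and hence injective.

By Steps 1 and 2, $(dv_F)_F$ identifies the algebra of $W$ over $R'$ with the product of the untwisted algebras of the $F$, base changed along the $\phi_F$. It identifies $\theta_W$ with $\sum\theta_F$. By the chain rule it also respects the derivations. Therefore:

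$(*)$ *The modular idempotents of $W$, with their points $P_e$, are exactly those of the various $F$, base changed along $\phi_F$.*

### Step 4. The Seidel element

Restrict to one fibre of $W\to S$. Since $S$ is an affine curve, the image $\bar{\mathcal H}_W$ of $\mathcal H_W$ consists of all even classes invariant under $\mu$ and monodromy.

The kernel of restriction is an ideal of square zero for $\star$. Indeed, $S$ is the union of two open sets with contractible components. Classes $a,b$ in the kernel vanish over each of them, so $\mathrm{ev}_1^*a\cup\mathrm{ev}_2^*b=0$. Thus every character of the quantum algebra factors through $\bar{\mathcal H}_W\otimes R$.

On the fibre we use Iritani's shift operators [I1, §3, in particular Theorem 3.14 and Corollaries 3.15–3.16]. In our sign convention, his results say the following. There is an operator $\mathbb S$, defined without inverting $\lambda$ or $z$, such that
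$$i_F^*M_W\,\mathbb S1=t^{m_F}\,\Delta_F\cdot(i_F^*M_W1)|_{\lambda\mapsto\lambda+z}.\tag{5.4}$$
Here $m_F$ is an integer. The factor $\Delta_F$ is a characteristic class of the $N_w$, regular at $z=0$, where it equals $\prod_we_{\mathbb T}(N_w)^w$. At $z=0$ the operator $\mathbb S$ is quantum multiplication by the *Seidel element* $\eta$. The Seidel element $\eta'$ of the inverse action satisfies $\eta\star\eta'=t^m$ for some integer $m$.

These data are invariant under $\mu$ and monodromy, so $\eta,\eta'\in\bar{\mathcal H}_W\otimes R$.

Multiply (5.4) by $(M^{\rm tw}_{\sigma_F})^{-1}$. The left side becomes $\Psi_F\mathbb S1$, which has no negative powers of $z$. The right side becomes $t^{m_F}$ times a series in $t,\tau$ with constant term $\Delta_F$. Set $z=0$, and use Lemma 3.2 together with $\Psi_F1=1+O(t,\tau)$. On the fibre we get
$$d\sigma_F(\eta)=t^{m_F}\Big(\prod_we_{\mathbb T}(N_w)^w+O(t,\tau)\Big).\tag{5.5}$$
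The product in (5.5) equals $\gamma_F\lambda^{c_F}$ plus a nilpotent class, for some $\gamma_F\in\mathbb Q^*$.

### Step 5. Reciprocity

Let $k$ be an algebraic closure of $\mathbb C(y)$, for new variables $y=(y_i)$. The substitution $\tau_i=ty_i$ embeds $R\subset R'$ into
$$\mathcal O=k[\lambda][[t]]\ \subset\ \mathcal O'=k((\epsilon))[[t]].$$
Now let $\mathbf K$ be an algebraic closure of $\mathrm{Frac}\,\mathcal O'$, with its $t$-adic valuation. A modular idempotent $e$ of $W$ belongs to some $F=F(e)$. It has a point $P_e\in\bar B(\mathbf K)$ with reduction $\bar P_e$, and its character takes a value $\eta_e\in\mathbf K$ on $\eta$. We know three things.

**(a)** Both $\eta_e$ and $t^m/\eta_e$ are integral over $\mathcal O$, by Step 4.

**(b)** For $F=F(e)$, the element $t^{-m_F}\eta_e$ is a unit with residue $\gamma_F\lambda^{c_F}$. This follows from (5.5), since $\star^{\rm tw}$ reduces to the cup product.

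**(c)** The divisor $\sum_{F(e)=F}\bar P_e$ has class $I(F,h|_F)$. This follows from $(*)$, since $\delta_F$ extends over $R_F$ and $\phi_F(t)=t$.

By (c), it suffices to show that $\sum c_{F(e)}\bar P_e$ is principal when $e$ runs over one Galois orbit over $\mathrm{Frac}\,\mathcal O$. Such an orbit is the set of embeddings into $\mathbf K$ of a finite extension $L$ of $\mathrm{Frac}\,\mathcal O$. It comes with a point $P\in\bar B(L)$ and an element $\eta\in L^*$.

Let $\Sigma$ be the normalization in $L$ of the closure of $P$ in $\bar B\times\mathrm{Spec}\,\mathcal O$. Since $\mathcal O$ is excellent, $\Sigma$ is a normal two-dimensional scheme, proper over $\mathcal O$. It has a morphism $P:\Sigma\to\bar B_k$.

For a prime divisor $D\subset\Sigma$, consider the tame symbol
$$\partial_D=\pm\big(\eta^{\mathrm{ord}_Dt}\,t^{-\mathrm{ord}_D\eta}\big)\big|_D .$$
On a two-dimensional noetherian local domain, the orders of vanishing of the tame symbols of two rational functions sum to zero [St]. Applying this at each closed point of $\Sigma$ gives an identity of zero-cycles
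$$\sum_D\mathrm{div}_D(\partial_D)=0.\tag{5.6}$$
There are three kinds of $D$.

* If $D\not\subset\{t=0\}$, then $t$ and $\eta$ are units along $D$ by (a), and the symbol is trivial.
* If $D$ maps to a closed point of $\mathrm{Spec}\,\mathcal O$, then $D$ is a complete curve over $k$. So $P_*\mathrm{div}_D(\partial_D)$ is principal.
* Otherwise $D$ is finite over $\mathbb A^1=\mathrm{Spec}\,k[\lambda]$. Put $n_D=\mathrm{ord}_Dt$. Exactly $n_D\deg(D/\mathbb A^1)$ embeddings $L\to\mathbf K$ induce the valuation of $D$. By (b), they all have the same $c_{F(e)}=:c_D$, and $\partial_D$ is a constant times $\lambda^{n_Dc_D}$.

Sum over divisors of the third kind to form the cycle $\mathcal Z=\sum n_Dc_D\,(P,\lambda)_*[D]$ on $\bar B_k\times\mathbb A^1$. By (5.6), its fibre at $\lambda=0$ is principal. Its geometric generic fibre is $\sum c_{F(e)}\bar P_e$. Since $\mathrm{Pic}(\bar B_k\times\mathbb A^1)=\mathrm{Pic}(\bar B_k)$, this fibre is principal too. Theorem 5.1 is proved. ∎

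**Corollary 5.2.** *The class $I(Y)=I(Y,h)$ is independent of $h$. Let $\mathcal V$ be an equivariant vector bundle of rank $r$ on $Y$, and let $Z\subset Y$ be an invariant smooth subfamily of codimension $c$. Then*
$$I(\mathbb P(\mathcal V))=r\,I(Y),\qquad I(\mathrm{Bl}_ZY)=I(Y)+(c-1)\,I(Z).$$

*Proof.* Apply Theorem 5.1 three times.

First take $W=\mathrm{Proj}\,\mathrm{Sym}(h_1\oplus h_2)$, polarized by $\mathcal O(1)$. Its fixed loci are $(Y,h_1)$ and $(Y,h_2)$, with weights $1$ and $-1$.

Next take $W=\mathbb P(\mathcal V\oplus\mathcal O)$. Its fixed loci are $Y$ and $\mathbb P(\mathcal V)$, with $c_F=r$ and $-1$.

Finally take $W=\mathrm{Bl}_{Z\times0}(Y\times\mathbb P^1)$. Its fixed loci are $\mathrm{Bl}_ZY$, $Y$ and $Z$, with $c_F=1$, $-1$ and $1-c$. ∎

## 6. Proof of Theorem B

By base change we may assume $K=\kappa((u))$, with $\kappa$ algebraically closed.

Let $\mathcal K$ be the abelian group generated by smooth projective $\mu$-varieties over $\kappa$, modulo additivity on disjoint unions and the two relations of Corollary 5.2. The Grothendieck group of $\mu$-varieties, with scissor relations only, is presented by smooth projective $\mu$-varieties and the relations
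$$[\mathrm{Bl}_ZY]-[\mathbb P(N_{Z/Y})]=[Y]-[Z].$$
This is the equivariant form of Bittner's theorem [Bi]. So that group maps to $\mathcal K$.

For a representation $V$ of $\mu$ we have $[V]=[\mathbb P(V\oplus1)]-[\mathbb P(V)]$. Hence $[Y\times V]$ and $[Y]$ have the same image in $\mathcal K$.

The ring $K_0^{\hat\mu}(\mathrm{Var}_\kappa)$ of [NS] is defined by the scissor relations and the relations $[Y\times V]=[Y\times\mathbb A^{\dim V}]$ for representations $V$ of $\hat\mu=\varprojlim\mu_n$. Taking fixed points under $\ker(\hat\mu\to\mu)$ therefore gives a homomorphism
$$K_0^{\hat\mu}(\mathrm{Var}_\kappa)\to\mathcal K$$
that kills all multiples of $\mathbb L-1$.

By [NS, Theorem 3.1.1] there is a ring homomorphism
$$\mathrm{Vol}:K_0(\mathrm{Var}_K)\to K_0^{\hat\mu}(\mathrm{Var}_\kappa),\qquad\mathbb L\mapsto\mathbb L.$$
We need one case of its defining formula. If a smooth proper variety has a regular proper model whose special fibre is $d$ times a smooth divisor, then its volume is the $\mu_d$-cover of that divisor obtained by normalized base change to $\kappa[[u^{1/d}]]$.

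Let $\mathcal A/\kappa[[u]]$ be the smooth model of the Jacobian of $X$, with special fibre $E$. The group $\mathcal A(K)$ is divisible and contains all torsion points, so $H^1(K,\mathcal A)=\mathrm{Hom}(\hat\mu,E_{\rm tors})$. Thus $X$ corresponds to an embedding $\iota:\mu\to E$, and $\mathrm{Jac}^aX$ corresponds to $a\iota$. The corresponding free quotients $(\mathcal A\times_{\kappa[[u]]}\kappa[[u^{1/d}]])/\mu$ are regular models. Fixing the sign of $\iota$ accordingly, we have
$$\mathrm{Vol}[\mathrm{Jac}^aX]=[E_a],$$
where $E_a$ is $E$ with $\mu$ acting through $a\iota$.

Suppose that $N\mathbb L^n([X]-[\mathrm{Jac}^aX])=0$. Then $N([E_1]-[E_a])=0$ in $\mathcal K$. This equality uses finitely many varieties and relations. They are all defined over a finitely generated subfield $\kappa_0\subset\kappa$.

Extend $j(E)$ to a transcendence basis of $\kappa_0$ over $\mathbb Q$, and send the other basis elements to algebraically independent complex numbers. This extends to an embedding of $\kappa_0$ in the function field of a complex curve $S$, on which $j(E)$ is nonconstant.

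Shrink $S$ so that it is smooth and affine and all the data spread out to families. The pair $(E,\iota)$ defines a nonconstant map $S\to B$ as in Lemma 4.1. By Corollary 5.2, the invariant $I$ for this $S$ respects every relation used. Lemma 4.1 now gives
$$N\big([\infty]-[\langle a\rangle^{-1}\infty]\big)=0\quad\text{in }\mathrm{Pic}\,X_1(d).$$
Applying $\langle a\rangle$ gives the first assertion of Theorem B.

The group $(\mathbb Z/d)^\times/\pm1$ acts freely on the orbit of $\infty$. Distinct points on a curve of positive genus are not linearly equivalent. So $N=1$ forces $a\equiv\pm1\pmod d$. ∎

**Remark.** The two theorems have independent proofs, and they can be checked against each other. At $\mathbb L=1$ the coefficients in Proposition 2.1 are $c_i(1)=i(3i-p)/2$. Our invariant therefore predicts that
$$\sum_{i=1}^r\frac{i(3i-p)}2\,\langle i\rangle^{-1}\infty$$
is principal on $X_1(p)$. This is true classically. With $\mathbf B_2$ the second Bernoulli polynomial, $c_i(1)=\frac{p^2}2\big(\mathbf B_2(2i/p)-\mathbf B_2(i/p)\big)$. So this is the divisor of the Siegel unit $\big(g_{2/p,0}(p\tau)/g_{1/p,0}(p\tau)\big)^p$ [KL].
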